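\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\operatorname{\mathbb E}}\newcommand{\p}{\mathbb P}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\cI}{\mathcal I}
\newcommand{\ii}{\mathrm i}\newcommand{\ud}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\MMSE}{\operatorname{MMSE}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}\newtheorem{rmk}[Th]{Remark}

\title{Iterated cleaning of eigenvalues is Bayes-optimal for wide quadratic networks}
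\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the estimation of a symmetric $d\times d$ matrix from a number of noisy linear measurements of order $d^2$. The main example is the learning of a quadratic neural network whose width is proportional to $d$. We prove that a message passing algorithm, which repeatedly cleans the eigenvalues of a matrix built from the data, reaches the Bayes-optimal error in polynomial time. This was predicted by Maillard, Troiani, Martin, Krzakala and Zdeborov\'a. The result holds for every compactly supported limit spectrum, every sampling rate and every positive noise level. The algorithm is given neither the spectrum nor the noise level.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
A network with $m$ hidden units and quadratic activation computes
\begin{equation}\label{net}
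x\in\R^d\longmapsto\frac1m\sum_{j=1}^m(w_j'x)^2=x'Sx,\qquad S:=\frac1m\sum_{j=1}^mw_jw_j'.
\end{equation}
Learning it from $N$ examples means estimating $S$ from $N$ rank-one measurements. When $m$ is proportional to $d$, the relevant sample size has order $d^2$. The analysis of this regime was put forward as an open problem in \cite{CKZ}.

By methods of statistical physics, Maillard, Troiani, Martin, Krzakala and Zdeborov\'a \cite{MTMKZ} made two predictions. The first is a formula for the smallest achievable error. The second is that this error is reached in polynomial time, by approximate message passing \cite{DMM} combined with a rotationally invariant estimator.

Xu, Maillard, Zdeborov\'a and Krzakala \cite{XMZK} proved the first prediction, for positive noise and outside a countable set of sampling rates. They assume that the prior on $S$ satisfies a log-concavity condition, which covers \eqref{net} with Gaussian weights when $\lim m/d\ne1$. Their proof is by interpolation and provides no algorithm. The exact error of a convex estimator was computed in \cite{ETZK}; in general it is larger than the optimal one.

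The second prediction has, to our knowledge, remained open. There are two obstacles.

First, the error of message passing with a non-separable denoiser is known to follow a scalar recursion when the measurement matrices are Gaussian \cite{BMN} or, under further conditions, have independent entries \cite{LWF}. The $d^2$ entries of $xx'$ are functions of only $d$ random variables.

Second, this recursion converges to its worst fixed point, whereas the optimal error may correspond to another one. This does happen for signals with independent coordinates, where it creates the so-called hard phases \cite{BKMMZ}. For \eqref{net}, the evidence against a hard phase was numerical.

\subsection{Contents of the paper}
\subsubsection{Purpose}
We prove the second prediction, for arbitrary spectra. The method comes from the work of Benaych-Georges, Bouchaud and Potters \cite{BBP} on cross-covariance matrices. They encode the best corrections of an empirical spectrum in an \emph{oracle function}, the trace of a resolvent against the unknown matrix. Then they make this function observable by applying the Stein formula to the resolvent.

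That argument needs only a Stein formula and some concentration. We show that both hold, asymptotically, for the error of each message passing iterate, although this error is not Gaussian and depends on all earlier steps.

\subsubsection{Main contributions}
\begin{itemize}
\item Theorem \ref{th:mono} states that the error of optimal cleaning, divided by the noise variance, is monotone. So the recursion has one fixed point, whatever the spectrum. The proof combines the Burgers equation with an inequality going back to Biane \cite{Biane}.
\item Theorem \ref{th:oracle} estimates the oracle function at each iteration and establishes the recursion for a class of measurements that includes rank-one ones. Its Stein formula is proved by removing one sample, in the spirit of the cavity method (see \cite{BHX} for separable denoisers).
\item Theorem \ref{th:opt} states that no estimator does better than the algorithm. For linear measurements, this also frees the formula of \cite{XMZK} from log-concavity and from exceptional sampling rates. Deducing optimality from an algorithm by integrating a mutual information is an idea used in \cite{DM}; we integrate in the sample size, as in \cite{RP}. A route through message passing was suggested in \cite{MTMKZ}.
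\item Corollary \ref{cor:net} applies these results to \eqref{net}. It includes the predicted sample size for vanishing error in the noiseless case.
\end{itemize}

\subsection{Notations}
Let $\cH$ be the space of real symmetric $d\times d$ matrices, with $\ip XY=\Tr XY$ and dimension $p=d(d+1)/2$. Euclidean norms are written $|\cdot|$, operator norms $\|\cdot\|$, and transposes $X'$. We set $\tr=\frac1d\Tr$ on $d\times d$ matrices. For $a\in\cH$, $a^*$ is the linear form $\ip a\cdot$. For a map $F$ on $\cH$, $DF$ is its differential and $\dv F=\Tr DF$. For a real function $f$, we set $\partial f(x,y)=\frac{f(x)-f(y)}{x-y}$, extended by the derivative on the diagonal.

Limits are taken as $d\to\infty$. A random element is $O(1)$ if every moment of its norm is bounded, and $o(1)$ if every such moment tends to zero. An $O(1)$ element that tends to zero in probability is $o(1)$. We write $o_\p$ for convergence in probability alone.

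\section{Main results and algorithm}

\subsection{Model}
Let $S=S_d\in\cH$ be deterministic, with $\|S\|\le K$ and with empirical spectral law tending to a law $\mu$. We observe the pairs $(a_i,y_i)$, where
\begin{equation}\label{model}
y_i=\frac{\ip{a_i}S}{\sqrt d}+\sqrt\Delta\,\xi_i\quad(1\le i\le N),\qquad\frac Np\to\delta\in(0,\infty).
\end{equation}
Here $\Delta\ge0$ is fixed, the $\xi_i$ are standard Gaussian, the $a_i$ are copies of a random $a\in\cH$, and all these variables are independent. We assume that, for a constant $C_0$:
\begin{itemize}
\item[(A1)] $\E aa^*$ is the identity of $\cH$, $\E e^{|\ip aX|/C_0}\le2$ whenever $|X|=1$, and $\p(|a|>C_0\sqrt p)\le e^{-2\sqrt p}$.
\item[(A2)] $\E|\ip a{Ba}-\Tr B|=o(p)$, uniformly over operators $B$ on $\cH$ with $\|B\|\le1$.
\end{itemize}
Both hold for a standard Gaussian vector of $\cH$. They also hold, as checked in Section \ref{app:design}, for
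\begin{equation}\label{rankone}
a=a(x):=(xx'-I_d)/\sqrt2,\qquad x\sim\mathcal N(0,I_d).
\end{equation}
The loss of an estimate $X$ is $\ell(X):=\tr(X-S)^2$.

Our benchmark is the Bayesian problem in which $S$ is replaced by $OSO'$, with $O$ a Haar orthogonal matrix. We call this law the \emph{orbit prior}. We denote by $\MMSE_d(N)$ the smallest expected loss in that problem. It is the error of a statistician who knows $\Delta$ and the eigenvalues of $S$, and has unlimited computing power.

\subsection{The error of optimal cleaning}
For $t\ge0$, let $\rho_t$ be the free convolution of $\mu$ with the semicircle law of variance $t$, and let $G_t(z)=\int(z-x)^{-1}\rho_t(\ud x)$ (see Section \ref{app:free}). For $t>0$, $\rho_t$ has a bounded density, and we set
\[
\cM(t):=t-\frac{4\pi^2t^2}3\int\rho_t(x)^3\ud x,\qquad\cM(0):=0.
\]
For $h$ of class $C^1$ with bounded derivative, and for $\eta>0$, set
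\begin{gather*}
\cR_t(h):=t-2t\iint\partial h\,\ud\rho_t\ud\rho_t+\int h^2\ud\rho_t,\\
h_{t,\eta}(x):=2t\Re G_t(x+2\ii\eta),\qquad\cM_\eta(t):=\cR_t(h_{t,\eta}).
\end{gather*}
The number $\cR_t(h)$ is the limit loss when each eigenvalue $\lambda$ of the matrix $Y$ below is replaced by $\lambda-h(\lambda)$. The next statement is essentially known \cite{BABP,MKMZ,PBM}. We include a proof because we need it for every $\mu$.

\begin{propo}\label{pr:den}
Let $t>0$ and $Y=S+\sqrt{2t/d}\,Z$, with $Z$ an independent standard Gaussian vector of $\cH$. Under the orbit prior,
\[
\lim_{d\to\infty}\E\ell(\E[S\,|\,Y])=\inf_h\cR_t(h)=\lim_{\eta\to0}\cM_\eta(t)=\cM(t).
\]
In particular, $\cM$ is nondecreasing and $0\le\cM(t)\le\min\{t,\int x^2\ud\mu\}$.
\end{propo}

\begin{Th}[Uniqueness of the fixed point]\label{th:mono}
The function $t\mapsto\cM(t)/t$ is nonincreasing on $(0,\infty)$. For $\Delta>0$, the equation
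\begin{equation}\label{fp}
E=\cM\Big(\frac{\Delta+E}\delta\Big)
\end{equation}
has exactly one solution $E_*=E_*(\delta,\Delta)\ge0$, which is continuous in $\delta$.
\end{Th}

For $\Delta=0$, we let $E_*$ be the largest solution of \eqref{fp}.

\subsection{Algorithm}
The following is the algorithm of \cite{MTMKZ}, with a regularized cleaning step and with all coefficients computed from the data.

\medskip
\noindent\textbf{Algorithm 1: iterated cleaning.}

\noindent\emph{Input:} the pairs $(a_i,y_i)$, a resolution $\eta>0$ and a number of steps $T$. \emph{Output:} $\hat S^T$.

\noindent Start from $\hat S^0=0$, $\hat r^{-1}=0$, $\hat b_0=0$. For $k=0,\ldots,T-1$:
\begin{enumerate}
\item Compute the residuals $\hat r_i^k=y_i-\ip{a_i}{\hat S^k}/\sqrt d+\hat b_k\hat r_i^{k-1}$, and $\hat t_k=p|\hat r^k|^2/N^2$.
\item Compute $\hat R^k=\hat S^k+\frac{\sqrt d}N\sum_i\hat r_i^ka_i$ and its spectral decomposition $\sum_j\lambda_j\mathbf u_j\mathbf u_j'$.
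\item Let $\hat G^k(z)=\tr(z-\hat R^k)^{-1}$ and $\hat f_k(x)=x-2\hat t_k\Re\hat G^k(x+2\ii\eta)$.
\item Set $\hat S^{k+1}=\sum_j\hat f_k(\lambda_j)\mathbf u_j\mathbf u_j'$ and $\hat b_{k+1}=\frac1N\sum_{i\le j}\partial\hat f_k(\lambda_i,\lambda_j)$.
\end{enumerate}
Each step takes $O(d^4)$ arithmetic operations and one diagonalization of a $d\times d$ matrix.

\subsection{Estimation of the oracle function}
The best replacement for $\lambda_j$ would be $\mathbf u_j'S\mathbf u_j$. These numbers are the residues of the oracle function
\[
\hat L^k(z):=\tr S(z-\hat R^k)^{-1}.
\]
Define deterministic sequences by
\begin{equation}\label{se}
E_0=\int x^2\ud\mu,\qquad t_k=\frac{\Delta+E_k}\delta,\qquad E_{k+1}=\cM_\eta(t_k).
\end{equation}

\begin{Th}[Oracle function along the iteration]\label{th:oracle}
Fix $k\ge0$, $\eta>0$ and $z$ with $\Im z>0$. Then $\hat t_k\to t_k$, $\hat G^k(z)\to G_{t_k}(z)$ and $\ell(\hat S^k)\to E_k$ in probability, and
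\begin{equation}\label{oracle}
\hat L^k(z)=z\hat G^k(z)-1-\hat t_k\hat G^k(z)^2+o_\p(1).
\end{equation}
The same holds if a vector of norm $o_\p(\sqrt N)$ is added to $y$ before running the algorithm.
\end{Th}

\begin{rmk}
Formula \eqref{oracle} explains step (3). For $x$ real and $g$ non-real, we have $\Im(xg-1-tg^2)/\Im g=x-2t\Re g$. So $\hat f_k$ is a regularization of the ratio $\Im\hat L^k/\Im\hat G^k$, as in \cite{BBP}.
\end{rmk}

\subsection{Optimality}

\begin{Th}[Iterated cleaning is Bayes-optimal]\label{th:opt}
Assume \textup{(A1)} and \textup{(A2)}.
\begin{itemize}
\item[(i)] Let $\Delta\ge0$ and $\varepsilon>0$. For every large enough $T$, and then every small enough $\eta$, both independent of $d$, we have $\p(\ell(\hat S^T)\le E_*+\varepsilon)\to1$.
\item[(ii)] For every $\Delta>0$ and every $\delta>0$, we have $\MMSE_d(N)\to E_*$.
\item[(iii)] If $\Delta=0$ and $\delta>1-\sum_x\mu(\{x\})^2$, then $E_*=0$.
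\end{itemize}
\end{Th}

\subsection{Consequences for quadratic networks}
Let $S$ be given by \eqref{net}, with independent $w_j\sim\mathcal N(0,I_d)$ and $m/d\to\kappa\in(0,\infty)$. Then $\mu$ is a Marchenko--Pastur law. We observe independent inputs $x_i\sim\mathcal N(0,I_d)$ and labels
\[
\tilde y_i=x_i'Sx_i/\sqrt{2d}+\sqrt\Delta\,\xi_i.
\]
The \emph{test error} of a predictor $P$ is $\E_x(P(x)-x'Sx/\sqrt{2d})^2$, for a new input $x$. Let $c$ be the average label. Run Algorithm 1 on the pairs $(a(x_i),\tilde y_i-c)$, and set $\hat P(x)=c+\ip{a(x)}{\hat S^T}/\sqrt d$.

\begin{cor}\label{cor:net}
Let $\kappa,\delta,\varepsilon>0$ and $\Delta\ge0$. For $T$ and $\eta$ as in Theorem \ref{th:opt}, the test error of $\hat P$ is at most $E_*+\varepsilon$ with probability tending to one. If $\Delta>0$, every learning rule has expected test error at least $E_*-o(1)$. If $\Delta=0$, then $E_*=0$ as soon as
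\[
\lim\frac N{d^2}>\frac{1-(1-\kappa)_+^2}2.
\]
\end{cor}

For $\kappa\le1$, the last bound is the threshold $\kappa-\kappa^2/2$ predicted in \cite{MTMKZ}.

\begin{rmk}[Scope]
The lower bounds are proved for $\Delta>0$. For $\Delta=0$ below the threshold, we prove only the upper bound. We do not treat the nonlinear channels, the noise inside the activation, or the rectangular matrices considered in \cite{XMZK}.
\end{rmk}

\section{Proofs}

In the next two subsections, we write
\[
G_t(x+\ii\eta)=u(x)-\ii v(x),\qquad Q_\eta(t):=\int v(x)^3\ud x.
\]
The function $v/\pi$ is the convolution of $\rho_t$ with the Poisson kernel $P_\eta$. Hence $Q_\eta(t)$ increases to $\pi^3\int\rho_t^3$ as $\eta\downarrow0$.

\subsection{Proof of Proposition \ref{pr:den}}
The proposition follows from two claims. The monotonicity of $\cM$ then holds because adding noise cannot decrease a Bayes risk.

\smallskip
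\noindent\textbf{Claim 1.} We have $\cR_t(h)\ge\cM(t)$ for every $h$, and
\begin{equation}\label{Meta}
\cM_\eta(t)\le t-\frac{4t^2}{3\pi}Q_\eta(t).
\end{equation}

\noindent\textbf{Claim 2.} We have $\E\ell(\E[S\,|\,Y])\to\inf_h\cR_t(h)$.

\smallskip
\emph{Proof of Claim 1.} Closing the contour gives $\int G_t(x+\ii\eta)^3\ud x=0$. The imaginary part of this identity is $\int u^2v=Q_\eta/3$. Next,
\[
h_{t,\eta}(x)=2t(P_\eta*u)(x)=-\frac{2t}\pi\int u(s)\Im\frac1{s+\ii\eta-x}\,\ud s.
\]
The divided difference of $x\mapsto(z-x)^{-1}$ is $(z-x)^{-1}(z-y)^{-1}$. Therefore
\[
\iint\partial h_{t,\eta}\,\ud\rho_t\ud\rho_t=-\frac{2t}\pi\int u(s)\Im\big(G_t(s+\ii\eta)^2\big)\ud s=\frac{4t}\pi\int u^2v.
\]
Jensen's inequality gives $\int h_{t,\eta}^2\ud\rho_t\le\frac{4t^2}\pi\int u^2v$, and \eqref{Meta} follows.

For any $h$, dominated convergence gives
\[
\iint\partial h\,\ud\rho_t\ud\rho_t=\lim_{\eta\to0}\iint\Re\frac{h(x)-h(y)}{x-y+\ii\eta}\,\rho_t(\ud x)\rho_t(\ud y)=\lim_{\eta\to0}2\int hu\,\ud\rho_t.
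\]
Completing the square, we get $\cR_t(h)\ge t-4t^2\limsup_{\eta\to0}\int u^2\ud\rho_t$. By \eqref{ward}, $|u|\le t^{-1/2}$. Also $v/\pi\to\rho_t$ in $L^1$. So $\int u^2\ud\rho_t-Q_\eta/(3\pi)\to0$, and $\cR_t(h)\ge\cM(t)$.

\smallskip
\emph{Proof of Claim 2.} The Gaussian Stein formula reads
\[
\E\tr(Y-S)h(Y)=\frac{2t}{d^2}\E\dv h(Y).
\]
The spectral law of $Y$ tends to $\rho_t$. By \eqref{div}, it follows that $\E\ell(Y-h(Y))\to\cR_t(h)$. The law of this loss is the same at all points of the orbit, and its square root is an $O(1/d)$-Lipschitz function of $Z$. So the convergence also holds in probability. This proves the upper bound.

For the lower bound, note that $|S|$ is constant on the orbit. Hence $Y\mapsto\E[S\,|\,Y]$ is a positive multiple of the gradient of the convex, conjugation-invariant function $\log\E_S\exp(\frac d{2t}\ip YS)$. Almost surely, $Y$ has distinct eigenvalues $\lambda_j$. Invariance under sign changes of its eigenvectors shows that $\E[S\,|\,Y]$ has the same eigenvectors, with some eigenvalues $\beta_j\in[-K,K]$. Apply the monotonicity of the gradient to $Y$ and to the matrix obtained by exchanging two eigenvectors. This gives $(\beta_i-\beta_j)(\lambda_i-\lambda_j)\ge0$. Thus $\beta_j=\beta(\lambda_j)$ for a random nondecreasing $\beta:\R\to[-K,K]$.

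Cut $\R$ into $n$ intervals of $\rho_t$-mass $1/n$. Round the values of $\beta$ at the cut points down to multiples of $K/n$. Interpolate them, by a fixed rule, into a nondecreasing $C^1$ function $f$ that is constant on the two unbounded intervals. Then $f$ lies in a finite set independent of $d$. On the $j$-th interval, $|f-\beta|\le\omega_j$, for numbers $\omega_j$ with sum at most $3K$. With probability tending to one, each interval contains at most $2d/n$ eigenvalues, and then
\[
\tr(f(Y)-\E[S\,|\,Y])^2\le18K^2/n.
\]
By the first paragraph, applied to each of the finitely many $f$, we have $\ell(f(Y))\ge\inf_h\cR_t(h)-o_\p(1)$. We conclude by letting $n\to\infty$. \qed

\subsection{Proof of Theorem \ref{th:mono}}
Let $t>0$, $\Im z>0$, $\omega=z-tG_t(z)$ and $q=t\,\partial_zG_0(\omega)$. By \eqref{ward}, $|q|<1$. The implicit function theorem, applied to $G_t(z)=G_0(z-tG_t(z))$, gives
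\[
t\,\partial_zG_t=\frac q{1+q},\qquad\partial_tG_t=-G_t\,\partial_zG_t.
\]
On the unit disc, $\Re\frac q{1+q}<\frac12$. On the line $\Im z=\eta$, we thus have
\[
2t\,\partial_xu\le1,\qquad\partial_tv=-\partial_x(uv).
\]
On this line, $G_t$ and $\partial_zG_t$ are $O(1/(1+|x|))$, locally uniformly in $t$. We may therefore differentiate under the integral and integrate by parts:
\[
\partial_tQ_\eta=-3\int v^2\partial_x(uv)=-2\int v^3\partial_xu.
\]
It follows that
\[
\partial_t(tQ_\eta)=\int v^3(1-2t\,\partial_xu)\ge0.
\]
Letting $\eta\to0$ shows that $t\int\rho_t^3$ is nondecreasing, which is the first assertion.

As $\cM$ is nondecreasing and $\cM(t)/t$ is nonincreasing, $\cM$ is $1$-Lipschitz on $[0,\infty)$: for $0<t<t'$ we have $0\le\cM(t')-\cM(t)\le(t'-t)\cM(t)/t$. Now let $\Delta>0$. With $s=\delta/(\Delta+E)$, equation \eqref{fp} is equivalent to
\begin{equation}\label{param}
E=\cM(1/s),\qquad\delta=s\Delta+s\cM(1/s).
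\end{equation}
The last expression is continuous and strictly increasing in $s$, and goes from $0$ to $\infty$. This proves the second assertion. \qed

\subsection{Proof of Theorem \ref{th:oracle}}
We first study the iteration with deterministic coefficients
\[
f_k(x)=x-h_{t_k,\eta}(x),\qquad b_0=0,\qquad b_{k+1}=\frac1\delta\iint\partial f_k\,\ud\rho_{t_k}\ud\rho_{t_k}.
\]
Let $S^k,R^k,r^k$ be the iterates of Algorithm 1 when $\hat f_k,\hat b_k$ are replaced by $f_k,b_k$.

Call a deterministic map $F:\cH\to\cH$ \emph{admissible} if, for a constant $C$ independent of $d$,
\[
|F(0)|\le C\sqrt d,\qquad\|DF(X)\|\le C,\qquad\|DF(X)-DF(\tilde X)\|\le C|X-\tilde X|.
\]
Complex-valued maps are treated through their real and imaginary parts. By the resolvent identity, the symmetric part of $X\mapsto B(z-X)^{-1}$ is admissible when $\|B\|$ and $1/\Im z$ are bounded. Since
\[
h_{t,\eta}(X)=-2t\Re\int(s+2\ii\eta-X)^{-1}\rho_t(\ud s),
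\]
the maps $h_{t,\eta}$ and $f_k$ are admissible. So are $X\mapsto X-S$ and the constant maps $S$ and $I_d$.

Set $\Gamma=\frac1N\sum_ia_ia_i^*$ and $c_{kj}=b_{j+1}\cdots b_k$, with $c_{kk}=1$. Define operators on $\cH$ by $U_{ll}=\mathrm{Id}$ and, for $k>l\ge0$,
\begin{equation}\label{resp}
V_{kl}=Df_{k-1}(R^{k-1})\,U_{k-1,l},\qquad U_{kl}=V_{kl}-\Gamma\sum_{j=l+1}^kc_{kj}V_{jl}.
\end{equation}
They are the derivatives of $S^k$ and $R^k$ with respect to a perturbation added to $R^l$. We shall prove by induction that
\begin{equation}\tag{$\mathrm H_k$}
\ell(S^k)=E_k+o(1),\qquad\tfrac1N\Tr V_{kl}=b_k\mathbf 1_{l=k-1}+o(1)\quad(0\le l<k).
\end{equation}
The induction step rests on the next proposition, proved in Section \ref{sec:key}.

\begin{propo}\label{pr:key}
Assume $(\mathrm H_k)$, and let $F,\tilde F$ be admissible. Then
\begin{align}
\E\tr(R^k-S)F(R^k)&=\frac{t_k}p\E\dv F(R^k)+o(1),\label{stein}\\
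\tfrac1N\Tr\big(DF(R^k)U_{kl}\big)&=o(1)\qquad(0\le l<k),\label{memory}\\
\operatorname{Var}\big(\tr F(R^k)\tilde F(R^k)\big)&=o(1),\label{conc}\\
|r^k|^2/N&=\Delta+E_k+o(1).\label{res}
\end{align}
\end{propo}

Clearly $(\mathrm H_0)$ holds. Assume $(\mathrm H_k)$, and write $R=R^k$, $t=t_k$, $\mathbf G=(z-R)^{-1}$ and $g=\E\tr\mathbf G$. By \eqref{conc}, $\tr\mathbf G=g+o(1)$.

Let $F(R)$ be the symmetric part of $B\mathbf G$, with $B$ deterministic and bounded. By \eqref{basis}, $\frac1p\dv F=\tr(B\mathbf G)\tr\mathbf G+O(1/d)$. So \eqref{stein} gives
\begin{equation}\label{steinG}
\E\tr B\mathbf G(R-S)=tg\,\E\tr B\mathbf G+o(1).
\end{equation}
As $\mathbf GR=z\mathbf G-I_d$, this says that $\E\tr B\mathbf G(z-tg-S)=\tr B+o(1)$. Choose $B=(z-tg-S)^{-1}$, whose norm is at most $1/\Im z$. We get
\[
g=\tr(z-tg-S)^{-1}+o(1).
\]
Every limit point of $g$ thus solves \eqref{pastur}, so $g\to G_t(z)$. Hence the spectral law of $R$ tends to $\rho_t$ in probability. Choosing instead $B=I_d$ in \eqref{steinG}, and using \eqref{conc}, we get
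\begin{equation}\label{oracle2}
\tr S\mathbf G=zg-1-tg^2+o(1).
\end{equation}

Let $h=h_{t,\eta}$. We have
\[
\ell(S^{k+1})=\tr(R-S)^2-2\tr(R-S)h(R)+\tr h(R)^2.
\]
Apply \eqref{stein}, \eqref{conc} and \eqref{div} to the first two terms. This gives $\ell(S^{k+1})=\cR_t(h)+o(1)=E_{k+1}+o(1)$. By \eqref{div} again,
\[
\tfrac1N\Tr V_{k+1,k}=\tfrac1N\dv f_k(R)=b_{k+1}+o(1).
\]
For $l<k$, \eqref{memory} with $F=f_k$ gives $\frac1N\Tr V_{k+1,l}=o(1)$. So $(\mathrm H_{k+1})$ holds.

It remains to compare the two iterations. Suppose that
\[
|\hat S^k-S^k|=o_\p(\sqrt d),\qquad|\hat r^{k-1}-r^{k-1}|=o_\p(\sqrt N),\qquad\hat b_k-b_k=o_\p(1),
\]
as is the case for $k=0$. We have $\|\Gamma\|=O(1)$ by Section \ref{app:design}. Hence $|\hat r^k-r^k|=o_\p(\sqrt N)$ and $|\hat R^k-R^k|=o_\p(\sqrt d)$, even if $y$ is perturbed by $o_\p(\sqrt N)$. By \eqref{res}, $\hat t_k\to t_k$. By the Hoffman--Wielandt inequality, the spectral law of $\hat R^k$ tends to $\rho_{t_k}$. Therefore $\hat f_k-f_k$ and its derivative tend to zero uniformly on $\R$, in probability. As $f_k$ is Lipschitz on $\cH$, the three estimates hold at step $k+1$. All the assertions now transfer to Algorithm 1; in particular, \eqref{oracle} follows from \eqref{oracle2}. \qed

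\subsection{Proof of Proposition \ref{pr:key}}\label{sec:key}
We rescale so that one sample has an effect of order one. Let
\[
\gamma=\sqrt{N/d},\quad\alpha_i=a_i/\sqrt N,\quad\theta=\gamma S,\quad\theta^k=\gamma S^k,\quad\zeta^k=\gamma R^k.
\]
Then $y_i=\ip{\alpha_i}\theta+\sqrt\Delta\,\xi_i$, $\ell(S^k)=|\theta^k-\theta|^2/N$, and
\begin{equation}\label{iter}
r_i^k=y_i-\ip{\alpha_i}{\theta^k}+b_kr_i^{k-1}=\sum_{j=0}^kc_{kj}(y_i-\ip{\alpha_i}{\theta^j}),\qquad\zeta^k=\theta^k+\sum_ir_i^k\alpha_i.
\end{equation}
An admissible $F$ becomes $\varphi(\zeta)=\gamma F(\zeta/\gamma)$. Its differential is bounded and $C/\gamma$-Lipschitz, and $\gamma\to\infty$. So $\varphi$ is asymptotically affine at distances of order one.

Since $\|\Gamma\|=O(1)$, the vectors $r^k,\theta^k,\zeta^k,\varphi(\zeta^k)$ are $O(\sqrt N)$, and the operators $U_{kl},V_{kl}$ are $O(1)$.

A bar indicates that the first sample has been removed from all sums, with $N$ and the coefficients unchanged. Barred objects obey the same bounds, and are independent of $(a_1,\xi_1)$. Write $\alpha=\alpha_1$ and $\varrho_k=r_1^k$. By (A1), $|\alpha|=O(1)$. Let a vector $\bar X=O(\sqrt N)$ and an operator $\bar B=O(1)$ be independent of the first sample. Then (A1) and (A2) give
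\begin{equation}\label{indep}
\ip\alpha{\bar X}=O(1),\qquad\ip\alpha{\bar B\alpha}=\tfrac1N\Tr\bar B+o(1).
\end{equation}

\subsubsection{Effect of one sample}
We claim that, for every $k$, $\varrho_k=O(1)$ and
\begin{equation}\label{lin}
\theta^k-\bar\theta^k=\sum_{l<k}\varrho_l\bar V_{kl}\alpha+o(1),\qquad\zeta^k-\bar\zeta^k=\sum_{l\le k}\varrho_l\bar U_{kl}\alpha+o(1).
\end{equation}
We argue by induction. The first expansion is trivial for $k=0$. For $k\ge1$, it follows from the second one at step $k-1$ by Taylor's formula, the remainder being $O(1/\gamma)$. Next,
\begin{equation}\label{rho}
\varrho_k=\ip\alpha{\theta-\bar\theta^k}+\sqrt\Delta\,\xi_1-\ip\alpha{\theta^k-\bar\theta^k}+b_k\varrho_{k-1},
\end{equation}
which is $O(1)$ by \eqref{indep}. Finally, \eqref{iter} gives the identity
\[
\zeta^k-\bar\zeta^k=\theta^k-\bar\theta^k-\bar\Gamma\sum_{j\le k}c_{kj}(\theta^j-\bar\theta^j)+\varrho_k\alpha.
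\]
Inserting the first expansion and using \eqref{resp} yields the second one.

The operators have a similar expansion. For $k\ge l$, define the linear form
\[
\pi_{kl}=-\alpha^*\sum_{j=l+1}^kc_{kj}V_{jl}.
\]
It is $O(1)$, and $\pi_{ll}=0$. For $k>l$,
\begin{equation}\label{pi}
\pi_{kl}=-\alpha^*V_{kl}+b_k\pi_{k-1,l},\qquad U_{kl}=V_{kl}-\bar\Gamma\sum_{j=l+1}^kc_{kj}V_{jl}+\alpha\pi_{kl}.
\end{equation}
By \eqref{lin}, $\|DF(R^j)-DF(\bar R^j)\|=o(1)$ for every $j$ and every admissible $F$. Induction on $k$, with $l$ fixed, then gives, in operator norm,
\begin{equation}\label{lin2}
V_{kl}=\bar V_{kl}+\sum_{l<j<k}\bar V_{kj}\alpha\pi_{jl}+o(1),\qquad U_{kl}=\bar U_{kl}+\sum_{l<j\le k}\bar U_{kj}\alpha\pi_{jl}+o(1).
\end{equation}
The two sums have bounded rank. So adding or removing bars in $\frac1N\Tr(DF(R^k)U_{kl})$, $\frac1N\Tr(DF(R^k)V_{kl})$ or $\frac1N\Tr V_{kl}$ changes these traces by $o(1)$.

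\subsubsection{Proof of \eqref{memory}}
By $(\mathrm H_k)$ and \eqref{indep},
\[
\ip\alpha{\bar V_{kj}\alpha}=b_k\mathbf 1_{j=k-1}+o(1)\qquad(j<k).
\]
Insert \eqref{lin} in \eqref{rho}, and \eqref{lin2} in the first identity of \eqref{pi}. In both cases the terms containing $b_k$ cancel, and we are left with
\begin{equation}\label{loo}
\varrho_k=\ip\alpha{\theta-\bar\theta^k}+\sqrt\Delta\,\xi_1+o(1),\qquad\pi_{kl}=-\alpha^*\bar V_{kl}+o(1)\quad(l<k).
\end{equation}
Let $J=DF(R^k)$ and $l<k$. Let $\pi_{kl}^{(i)}$ be defined as $\pi_{kl}$, with $\alpha_i$ in place of $\alpha$. Since $\Gamma=\sum_i\alpha_i\alpha_i^*$, \eqref{resp} gives
\[
\Tr JU_{kl}=\Tr JV_{kl}+\sum_{i=1}^N\pi_{kl}^{(i)}J\alpha_i.
\]
By \eqref{loo} and \eqref{indep},
\[
\pi_{kl}J\alpha=-\ip\alpha{\bar V_{kl}\bar J\alpha}+o(1)=-\tfrac1N\Tr JV_{kl}+o(1).
\]
By exchangeability, the same holds for each $i$, with identically distributed errors. Averaging over $i$ proves \eqref{memory}.

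\subsubsection{Proof of \eqref{stein}}
By \eqref{iter} and exchangeability,
\[
\tfrac1N\E\ip{\zeta^k-\theta^k}{\varphi(\zeta^k)}=\E\varrho_k\ip\alpha{\varphi(\zeta^k)}.
\]
By \eqref{lin}, then \eqref{indep} and \eqref{memory},
\begin{align*}
\ip\alpha{\varphi(\zeta^k)}&=\ip\alpha{\varphi(\bar\zeta^k)}+\sum_{l\le k}\varrho_l\ip\alpha{\bar J\bar U_{kl}\alpha}+o(1)\\
&=\ip\alpha{\varphi(\bar\zeta^k)}+\varrho_k\tfrac1N\Tr\bar J+o(1).
\end{align*}
Multiply by $\varrho_k$, use \eqref{loo}, and integrate over $(a_1,\xi_1)$. This gives
\[
\E\varrho_k\ip\alpha{\varphi(\zeta^k)}=\frac1N\E\ip{\theta-\bar\theta^k}{\varphi(\bar\zeta^k)}+\E\Big[\Big(\Delta+\frac{|\theta-\bar\theta^k|^2}N\Big)\frac{\Tr\bar J}N\Big]+o(1).
\]
Removing the bars costs $o(1)$. With $(\mathrm H_k)$, we obtain
\[
\frac1N\E\ip{\zeta^k-\theta}{\varphi(\zeta^k)}=\frac{\Delta+E_k}N\E\Tr J+o(1).
\]
The left side equals $\E\tr(R^k-S)F(R^k)$, so this is \eqref{stein}.

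\subsubsection{Proof of \eqref{conc} and \eqref{res}}
Let $\bar X=O(\sqrt N)$ be independent of the first sample. By \eqref{lin} and the first part of \eqref{indep},
\begin{equation}\label{orth}
\ip{\bar X}{\zeta^j-\bar\zeta^j}=o(\sqrt N),\qquad\ip{\bar X}{\theta^j-\bar\theta^j}=o(\sqrt N).
\end{equation}
Let $\Psi=\tr F(R^k)\tilde F(R^k)=\frac1N\ip{\varphi(\zeta^k)}{\tilde\varphi(\zeta^k)}$. Let $\bar X$ be the gradient of $\ip\varphi{\tilde\varphi}$ at $\bar\zeta^k$. By Taylor's formula and \eqref{orth},
\[
N(\Psi-\bar\Psi)=\ip{\bar X}{\zeta^k-\bar\zeta^k}+O(\sqrt N/\gamma+1)=o(\sqrt N).
\]
The Efron--Stein inequality gives $\operatorname{Var}\Psi\le N\E|\Psi-\bar\Psi|^2\to0$, which is \eqref{conc}.

Now let $\Psi=|r^k|^2/N$. For $i\ge2$, we have $r_i^k-\bar r_i^k=-\sum_jc_{kj}\ip{\alpha_i}{\theta^j-\bar\theta^j}$. With $\bar X=\sum_{i\ge2}\bar r_i^k\alpha_i$, it follows that
\[
N(\Psi-\bar\Psi)=-2\sum_{j\le k}c_{kj}\ip{\bar X}{\theta^j-\bar\theta^j}+O(1)=o(\sqrt N).
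\]
So $\operatorname{Var}\Psi\to0$ again. Finally, $\E\Psi=\E\varrho_k^2\to\Delta+E_k$ by \eqref{loo}. \qed

\subsection{Proof of Theorem \ref{th:opt}}

\subsubsection{Proof of (i)}
Let $E_0^\circ=E_0$ and $E_{k+1}^\circ=\cM((\Delta+E_k^\circ)/\delta)$. The function $\cM$ is continuous, nondecreasing and at most $E_0$. So $E_k^\circ$ decreases to the largest solution $E_*$ of \eqref{fp}.

The right side of \eqref{Meta} is continuous in $t\ge0$, and decreases to $\cM(t)$ as $\eta\downarrow0$. By Dini's theorem and Claim 1, $\cM_\eta\to\cM$ uniformly on bounded sets. Hence, for fixed $T$, the number $E_T$ of \eqref{se} tends to $E_T^\circ$ as $\eta\to0$. We conclude by Theorem \ref{th:oracle}.

\subsubsection{Proof of (ii)}
Projecting $\hat S^T$ on the ball $\{|X|^2\le K^2d\}$ makes its loss bounded and does not increase it. Part (i) holds along every deterministic sequence $S_d$, hence uniformly on the orbit. Therefore, for every $\delta$,
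\begin{equation}\label{upper}
\limsup\MMSE_d(N)\le E_*(\delta,\Delta).
\end{equation}

Let $I_d(n)$ be the mutual information between $S$ and the first $n$ samples, under the orbit prior. Given these samples and $a_{n+1}$, the label $y_{n+1}$ can be predicted with mean square error $\Delta+\MMSE_d(n)$, by (A1). Gaussian laws maximize entropy for a given second moment, so
\[
I_d(n+1)-I_d(n)\le\tfrac12\log(1+\MMSE_d(n)/\Delta).
\]
Set $\psi_d(x)=\log(1+\MMSE_d(\lfloor xp\rfloor)/\Delta)$ and $\psi(x)=\log(1+E_*(x,\Delta)/\Delta)$. For an integer $A$, summing gives
\begin{equation}\label{area1}
\frac2pI_d(Ap)\le\int_0^A\psi_d.
\end{equation}

Next we bound $I_d(Ap)$ from below. Let $\cI(s)=\int_0^s\cM(1/\sigma)\ud\sigma$. The identity of \cite{GSV} reads
\[
\frac{\ud}{\ud\lambda}I(S;\sqrt\lambda S+Z)=\frac12\E\big|S-\E[S\,|\,\sqrt\lambda S+Z]\big|^2.
\]
With Proposition \ref{pr:den} and dominated convergence, it gives $\frac2pI(S;Y)\to\cI(1/t)$.

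Let $\tau=1-C_1/\sqrt A$, with $C_1$ as in \eqref{alpt} and $A>\max\{1,C_1^2\}$. With probability tending to one, $\sum_{i\le Ap}a_ia_i^*\succeq\tau Ap\,\mathrm{Id}$. For such $a_i$, the least squares estimator equals $S$ plus a Gaussian noise of covariance
\[
d\Delta\Big(\sum_ia_ia_i^*\Big)^{-1}\preceq\frac2d\,\frac\Delta{\tau A}\,\mathrm{Id}.
\]
By adding independent noise, we can produce $Y$ with $t=\Delta/(\tau A)$. The data processing inequality and the bound $\cM(1/\sigma)\le1/\sigma$ now give
\begin{equation}\label{area2}
\liminf\frac2pI_d(Ap)\ge\cI(\tau A/\Delta)\ge\cI(A/\Delta)+\log\tau.
\end{equation}

We compare this with $\int_0^A\psi$. Along the locally Lipschitz curve \eqref{param}, the relation $\delta=s(\Delta+E)$ implies
\[
\ud\big[\cI(s)+\delta\log(1+E/\Delta)-sE\big]=\log(1+E/\Delta)\,\ud\delta.
\]
The bracket vanishes as $s\to0$. Take the point $(s,E)$ of the curve where $\delta=A$. There $s\le A/\Delta$ and $sE\le1$, so
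\begin{equation}\label{area3}
\int_0^A\psi\le\cI(s)+\frac{AE}\Delta-sE=\cI(s)+\frac{sE^2}\Delta\le\cI(A/\Delta)+\frac1{s\Delta}.
\end{equation}
As $A\to\infty$, we have $s\to\infty$ and $\tau\to1$. By \eqref{area1}, \eqref{area2} and \eqref{area3}, $\limsup_d\int_0^A(\psi-\psi_d)$ is thus bounded above by a quantity that tends to zero.

By \eqref{upper} and dominated convergence, $\int_0^A(\psi_d-\psi)_+\to0$. Hence the integral of $(\psi-\psi_d)_+$ over any fixed bounded interval tends to zero.

Suppose that $\MMSE_d(N)\le E_*(\delta,\Delta)-\varepsilon$ along a subsequence, with $\varepsilon>0$. The function $\MMSE_d$ is nonincreasing and, by Theorem \ref{th:mono}, $E_*$ is continuous in $\delta$. So, along this subsequence, $\psi-\psi_d$ eventually exceeds a positive constant on a fixed interval to the right of $\delta$. This is a contradiction.

\subsubsection{Proof of (iii)}
Let $\Sigma(t)=\iint\log|x-y|\,\rho_t(\ud x)\rho_t(\ud y)$. Voiculescu proved \cite{V1,V2} that
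\[
\frac{\ud\Sigma}{\ud t}=\frac{2\pi^2}3\int\rho_t^3,\qquad\limsup_{t\to0}\frac{\Sigma(t)}{|\log\sqrt t|}=-\sum_x\mu(\{x\})^2.
\]
The first expression equals $(1-\cM(t)/t)/(2t)$. By Theorem \ref{th:mono}, $\cM(t)/t$ tends to its supremum as $t\to0$. The second formula identifies this supremum as $1-\sum_x\mu(\{x\})^2$. If $\delta$ is larger, then $\cM(E/\delta)<E$ for all $E>0$. \qed

\subsection{Proof of Corollary \ref{cor:net}}
Almost surely, $\|S\|$ stays bounded and the spectral law of $S$ tends to the Marchenko--Pastur law. The only possible atom of this law has mass $(1-\kappa)_+$.

With $a_i=a(x_i)$ and $y_i$ as in \eqref{model}, we have $\tilde y_i=y_i+\Tr S/\sqrt{2d}$. So $\tilde y_i-c=y_i-c_0$, where $c_0=\frac1N\sum_iy_i=o_\p(1)$ because $\E a=0$. This perturbation is allowed by Theorem \ref{th:oracle}. The test error of $\hat P$ is $\ell(\hat S^T)+c_0^2$. The first and last assertions follow as in Theorem \ref{th:opt}(i) and (iii), conditionally on $S$.

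For the lower bound, project a square-integrable predictor $P$ orthogonally on the space of functions $x\mapsto\ip{a(x)}X/\sqrt d$, $X\in\cH$. This gives an estimator $X$ whose loss is at most the test error of $P$. Conditionally on its eigenvalues, $S$ follows the orbit prior and $\Tr S$ is known, so observing $\tilde y$ is equivalent to observing $y$. We conclude by Theorem \ref{th:opt}(ii) and Fatou's lemma. \qed

\section{Appendix}

\subsection{Free convolution with a semicircle law}\label{app:free}
We use the following facts from \cite{Pastur,Biane}. For $\Im z>0$, $G_t(z)$ is the only solution with $\Im g\le0$ of
\begin{equation}\label{pastur}
g=\int\frac{\mu(\ud x)}{z-tg-x}.
\end{equation}
The law $\rho_t$ is supported in $[-K-2\sqrt t,K+2\sqrt t]$. It is the limit spectral law of the matrix $Y$ of Proposition \ref{pr:den}.

Let $t>0$ and $\omega=z-tG_t(z)$. The Cauchy--Schwarz inequality and the imaginary part of \eqref{pastur} give
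\begin{equation}\label{ward}
t|G_t(z)|^2\le t\int\frac{\mu(\ud x)}{|\omega-x|^2}=\frac{\Im\omega-\Im z}{\Im\omega}<1.
\end{equation}
In particular, $\rho_t$ has a bounded density.

\subsection{Linear algebra}
Let $f$ be $C^1$ with bounded derivative. Then $X\mapsto f(X)$ is $C^1$ on $\cH$. Its differential is self-adjoint, with eigenvalues $\partial f(\lambda_i,\lambda_j)$, $i\le j$, where the $\lambda_i$ are the eigenvalues of $X$ \cite[Th. V.3.3]{Bhatia}. So this map is Lipschitz and
\begin{equation}\label{div}
\frac1p\dv f(X)=\frac1{d^2}\sum_{i,j}\partial f(\lambda_i,\lambda_j)+O(1/d).
\end{equation}
If $e$ runs over an orthonormal basis of $\cH$, then for any $d\times d$ matrices $M_1,M_2$,
\begin{equation}\label{basis}
\sum_e\Tr(eM_1eM_2)=\tfrac12\big(\Tr M_1\Tr M_2+\Tr M_1M_2'\big).
\end{equation}

\subsection{Measurement matrices}\label{app:design}
Theorem 1 of \cite{ALPT} applies to $n\ge p$ independent isotropic vectors of $\R^p$ with uniformly subexponential marginals, such that $\p(\max_i|a_i|>C_0\sqrt p)\le e^{-\sqrt p}$. Under (A1), this covers $p\le n=O(p)$ for large $d$. It gives
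\begin{equation}\label{alpt}
\p\Big(\Big\|\frac1n\sum_{i\le n}a_ia_i^*-\mathrm{Id}\Big\|>C_1\sqrt{p/n}\Big)\le2e^{-c_1\sqrt p},
\end{equation}
where $C_1,c_1>0$ depend only on $C_0$. Take $n=\max\{N,p\}$, and use $\|\Gamma\|\le\frac1N\sum_i|a_i|^2=O(p)$ on the exceptional event. This shows that $\|\Gamma\|=O(1)$.

Let us check the assumptions for \eqref{rankone}. If $X\in\cH$ has eigenvalues $\lambda_j$, then $\ip aX$ has the law of $\sum_j\lambda_j(x_j^2-1)/\sqrt2$, where the $x_j$ are the coordinates of $x$. This variable is centered, has variance $|X|^2$, and is subexponential with a constant of order $|X|$. Moreover $|a|\le(|x|^2+\sqrt d)/\sqrt2$ and $\p(|x|^2>10d)\le e^{-2d}$. This proves (A1).

For (A2), we may take $B$ self-adjoint. The function $x\mapsto\ip a{Ba}$ has mean $\Tr B$ and gradient $2\sqrt2\,(Ba)x$. By the Gaussian Poincar\'e inequality, its variance is at most $8\E|a|^2|x|^2=O(d^3)=o(p^2)$.

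\end{document}
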